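\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\aut}{Aut}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AAA}{\mathcal{A}}

\title[Margulis Lemma for discrete group actions]{Margulis Lemma for discrete group actions on RCD(K,N) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Margulis Lemma, with uniformly bounded index and the sharp bound on the nilpotent length, for every discrete group of isometries of an $\RCD(K,N)$ space. The action need not be free and need not preserve the measure. We also obtain the local form of the Kapovitch--Wilking theorem on these spaces. The main tool is a Harnack type inequality for displacement functions along horizontal geodesics.
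\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we prove a Margulis Lemma with bounded index for all discrete groups of isometries of $\RCD(K,N)$ spaces. Call a group \textit{$\ell$-nilpotent} if it has a central series with at most $\ell$ factors, each of them cyclic. In the language of \cite{KW11,DSZZ23}, this says that it has a nilpotent basis of length $\leq \ell$. We write $\iso(X)$ for the group of all isometries of $(X,d)$, whether or not they preserve the measure.

\begin{Thm}\label{thm:main}
Given $K\in\R$ and $N\in[1,\infty)$, one can find $\varepsilon>0$ and $C\in\mathbb N$ with the following property. Let $(X,d,\mm,p)$ be a pointed $\RCD(K,N)$ space of rectifiable dimension $n$, and let $\Gamma\leq\iso(X)$ be discrete. Then the group
\[ \langle \gamma\in\Gamma \mid d(\gamma p,p)\leq\varepsilon\rangle \]
has an $n$-nilpotent normal subgroup of index $\leq C$.
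\end{Thm}

\begin{Thm}\label{thm:local}
Given $K\in\R$ and $N\in[1,\infty)$, one can find $\varepsilon>0$ and $C\in\mathbb N$ such that for every pointed $\RCD(K,N)$ space $(X,d,\mm,p)$ of rectifiable dimension $n$, the image of
\[ \pi_1(B_\varepsilon(p),p)\to\pi_1(B_1(p),p) \]
has an $n$-nilpotent normal subgroup of index $\leq C$.
\end{Thm}

\begin{Cor}\label{cor:jordan}
Let $X$ be an $\RCD(K,N)$ space of rectifiable dimension $n$, and let $\Gamma\leq\iso(X)$ be discrete.
\begin{enumerate}
\item If $\Gamma$ has an orbit of diameter $\leq D$, then it has an $n$-nilpotent subgroup of index $\leq C(K,N,D)$.
\item If $K=0$, then $\Gamma$ has a nilpotent subgroup of class $\leq n$ and index $\leq C(N)$.
\end{enumerate}
\end{Cor}

For Riemannian manifolds, Theorem \ref{thm:local} is due to Kapovitch--Wilking \cite{KW11}. Deng--Santos-Rodr\'iguez--Zamora--Zhao proved it for $\RCD(K,N)$ spaces with $\pi_1(X,p)$ in place of $\pi_1(B_1(p),p)$ \cite{DSZZ23}. Their theorem concerns deck transformations, which act freely and preserve the measure, and it is a consequence of either Theorem \ref{thm:main} or Theorem \ref{thm:local}.

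Beyond that case, the results we know for $\RCD$ spaces give no bound on the index. Breuillard--Green--Tao treat any discrete action on a space with bounded packing, but their bound holds only modulo a finite normal subgroup of uncontrolled order \cite[Corollary 11.17]{BGT12}. Cucinotta--Magnabosco--Semola proved a local Margulis Lemma in which the index is finite but not controlled, and they state the expectation that the full theorem of \cite{KW11} extends to $\RCD$ spaces \cite[Appendix A]{CMS26}. Theorem \ref{thm:local} confirms this. Non-free measure preserving actions appear in the work of Fu--Song on orbifold fundamental groups, where virtual nilpotence is deduced from \cite{BGT12} (see \cite[Section 9]{FS26}). Theorem \ref{thm:main} bounds the index for such actions as well.

\begin{Rem}
The length $n$ is optimal, as $\varepsilon\mathbb Z^n$ acting on $\R^n$ shows. Packing alone does not bound the index. Indeed, take the rooted tree of depth $j$ in which each inner vertex has five children and the edges at depth $l$ have length $2^{-l}$. These trees are uniformly doubling. The group $(A_5)^j$ acts on them fixing the root, and its nilpotent subgroups have index $\geq 5^j$. As in \cite{KW11,DSZZ23}, our constants are not effective.
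\end{Rem}

The proofs in \cite{KW11,DSZZ23} flow along vector fields on the quotient of the space by the whole group, and so they need an invariant measure. We argue differently. The theory of approximate groups provides a finite subgroup $H$ modulo which Theorem \ref{thm:main} holds. We show that conjugation acts on $H$ by uniformly bi-Lipschitz automorphisms, and then we take $H$ apart one scale at a time. Only $H$ has to preserve a measure, and this can always be arranged. The last step is a reverse induction on the number of Euclidean factors, an idea we take from \cite{FY92,KW11,DSZZ23}.

Theorem \ref{thm:local} is reduced to the global statement by a conformal completion of the ball, based on the time change formula of Han--Sturm \cite{HS22}. This reduction could equally be combined with \cite{DSZZ23}.

\subsection{Main displacement estimates}

For $g\in\iso(X)$ and $x\in X$, write $|g|_x:=d(gx,x)$. Given a finite group $H\leq\iso(X)$, a geodesic $\sigma$ is \textit{horizontal} if its projection to $X/H$ is a geodesic of the same length. Kleiner's Lemma says that isotropy groups are constant along the interior of such a geodesic. The next result is a quantitative version of it.

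\begin{Thm}\label{thm:harnack}
Given $K$, $N$, $L>0$ and $\delta\in(0,1/2)$, there is $\Lambda\geq1$ such that the following holds. Let $X$ be an $\RCD(K,N)$ space, $H\leq\iso(X)$ a finite group, and $\sigma:[0,1]\to X$ a horizontal geodesic of length $\leq L$. Then
\[ |h|_{\sigma(s)}\leq\Lambda\,|h|_{\sigma(t)}\qquad\text{for all }h\in H\text{ and }s,t\in[\delta,1-\delta]. \]
\end{Thm}

The constant depends neither on the order of $H$ nor on the size of the displacement. We derive the estimate from the H\"older continuity theorem of Colding--Naber \cite{CN12} and Deng \cite{D25}, applied to the flat line bundles over $X/H$ defined by characters. No other regularity theory of flows is used.

For a compact group $H\leq\iso(X)$ and $h\in H$, set
\[ \|h\|^H_x:=\max_{z\in Hx}|h|_z . \]
If $\gamma\in\iso(X)$ normalizes $H$, then $\|\gamma^{-1}h\gamma\|^H_x=\|h\|^H_{\gamma x}$.

\begin{Cor}\label{cor:normalizer}
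Given $K$, $N$ and $\eta>0$, there is $\Lambda\geq1$ such that the following holds. Let $(X,d,\mm,p)$ be a pointed $\RCD(K,N)$ space, and let $H$ be a finite group of measure preserving isometries with $|h|_p\leq1$ for all $h\in H$. Then there is a Borel set $E\subset B_1(p)$ with $\mm(E)\geq(1-\eta)\mm(B_1(p))$ such that
\[ \|h\|^H_{\gamma x}\leq\Lambda\|h\|^H_x \]
for all $x\in E$, all $h\in H$, and all $\gamma\in\iso(X)$ that normalize $H$ and satisfy $|\gamma|_p\leq1$.
\end{Cor}

\subsection{Induction Theorem}

\begin{Def}
Let $(X_i,d_i,\mm_i,p_i)$ be pointed metric measure spaces. A sequence of groups $H_i\leq\iso(X_i)$ is \textit{small} if
\[ \sup\{|h|_x \mid h\in H_i,\ x\in B_R(p_i)\}\to0\quad\text{for each }R>0. \]
A sequence of Borel sets $E_i\subset B_1(p_i)$ is \textit{substantial} if $\liminf_i\mm_i(E_i)/\mm_i(B_1(p_i))>0$.
\end{Def}

\begin{Thm}\label{thm:induction}
Let $(X_i,d_i,\mm_i,p_i)$ be pointed $\RCD(K_i,N)$ spaces of rectifiable dimension $n$, with $K_i\to0$, that converge in the Gromov--Hausdorff sense to $(\R^k,0)$. Let $H_i$ be a small sequence of finite groups of measure preserving isometries, and let $\AAA_i\subset\aut(H_i)$ be subsets. Assume there are $\Lambda\geq1$ and a substantial sequence $E_i$ with
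\begin{equation}\label{eq:lip}
\|\varphi(h)\|^{H_i}_x\leq\Lambda\|h\|^{H_i}_x\qquad\text{for all }\varphi\in\AAA_i,\ h\in H_i,\ x\in E_i.
\end{equation}
Then, along a subsequence, there are integers $M$, $s\leq n-k$, and $a_1,\dots,a_s\geq0$ with $\sum_ja_j\leq n-k$, and chains of subgroups
\[ H_i=H_{i,1}\trianglerighteq L_{i,1}\trianglerighteq H_{i,2}\trianglerighteq\dots\trianglerighteq L_{i,s}\trianglerighteq H_{i,s+1}=\{e\}, \]
such that:
\begin{itemize}
\item Every $\varphi\in\AAA_i$ preserves every term of the chain.
\item $[H_{i,j}:L_{i,j}]\leq M$.
\item $L_{i,j}/H_{i,j+1}$ is abelian and is generated by $a_j$ elements.
\item The elements of $\AAA_i$ induce at most $M$ distinct automorphisms of $L_{i,j}/H_{i,j+1}$.
\end{itemize}
\end{Thm}

\subsection{Structure of the paper}

Section \ref{sec:preamble} lists the results we quote and proves three lemmas about groups. Section \ref{sec:nil} bounds the dimension of nilpotent Lie groups of isometries. Theorem \ref{thm:harnack} and Corollary \ref{cor:normalizer} are proved in Section \ref{sec:disp}.

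Section \ref{sec:rescale} contains a re-scaling lemma, which is used in Section \ref{sec:ind} to prove Theorem \ref{thm:induction}. In Section \ref{sec:ball} we complete a ball to an $\RCD$ space, and in Section \ref{sec:main} we prove Theorems \ref{thm:main} and \ref{thm:local} and Corollary \ref{cor:jordan}.

\section{Preamble}\label{sec:preamble}

\subsection{Notation}

There is no loss in assuming $K\leq0$ and $N\geq2$, and we do so throughout. The conditions $\RCD(K,N)$ and $\RCD^*(K,N)$ agree \cite{CM21,L24}. Measures have full support, and a single point counts as an $\RCD$ space of dimension $0$. Geodesics are minimizing and have constant speed. Products carry the $\ell^2$ metric, and $\lambda X$ stands for $(X,\lambda d)$. For $\Gamma\leq\iso(X)$ we set
\[ \Gamma(x,r):=\{\gamma\in\Gamma\mid|\gamma|_x\leq r\}. \]
The identity component of a Lie group $G$ is $G_0$. Note that subgroups and quotients of $\ell$-nilpotent groups are $\ell$-nilpotent.

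\subsection{$\RCD(K,N)$ spaces; volume, limits, isometries, and geodesics}

We begin with the Bishop--Gromov inequality and a consequence of the Brunn--Minkowski inequality \cite{S06}.

\begin{Thm}\label{thm:volume}
(Sturm) Let $(X,d,\mm)$ be an $\RCD(K,N)$ space, $x\in X$ and $R>0$.
\begin{enumerate}
\item For $r\leq R$ and $\lambda>1$ one has $\mm(B_{\lambda r}(x))\leq C(K,N,R,\lambda)\,\mm(B_r(x))$, and the constant tends to $1$ as $\lambda\to1$.
\item For $\eta>0$ there is $\delta_0(K,N,R,\eta)>0$ such that if $\delta\leq\delta_0$ and $A\subset B_R(x)$ is compact, then the set of points $\sigma(1-\delta)$, where $\sigma:[0,1]\to X$ is a geodesic from $x$ to a point of $A$, has measure $\geq(1-\eta)\mm(A)$.
\end{enumerate}
\end{Thm}

In particular, spheres of positive radius are null, and the usual covering, maximal function and differentiation theorems hold.

A point is \textit{$n$-regular} if all its tangent cones are $\R^n$. For a unique $n\leq N$, almost every point is $n$-regular \cite{MN19,BS20}. This number is the \textit{rectifiable dimension} $\dim X$.

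\begin{Thm}\label{thm:limits}
(Gigli--Mondino--Savar\'e, Kitabeppu, Gigli \cite{GMS15,K19,G14})
\begin{enumerate}
\item After normalizing the measures, any sequence of pointed $\RCD(K_i,N)$ spaces $X_i$ with $K_i\to K$ has a subsequence converging in the measured Gromov--Hausdorff sense to an $\RCD(K,N)$ space $X$. Moreover, $\dim X\leq\liminf_i\dim X_i$.
\item If an $\RCD(0,N)$ space $Y$ is isometric to $\R^k\times Y'$, then $\dim Y\geq k$, with equality only if $Y'$ is a point.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thm:isometries}
Let $(X,d,\mm)$ be an $\RCD(K,N)$ space and $H\leq\iso(X)$ a finite group.
\begin{enumerate}
\item (Guijarro--Santos-Rodr\'iguez, Sosa \cite{GS19,S18}) $\iso(X)$ is a Lie group, and the fixed point set of a non-trivial isometry is null.
\item (Santos-Rodr\'iguez \cite[Theorem A]{S20}) There is an $H$-invariant measure $\mm'$, equivalent to $\mm$, such that $(X,d,\mm')$ is $\RCD(K,N)$.
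\item (Galaz-Garc\'ia--Kell--Mondino--Sosa \cite{GKMS18}) If $H$ preserves $\mm$, then $X/H$ with the push-forward measure is $\RCD(K,N)$.
\item (Erbar--Kuwada--Sturm \cite{EKS15}) $X\times\R^2$ is $\RCD(K,N+2)$.
\end{enumerate}
\end{Thm}

The following is a special case of \cite[Theorem 1.1]{D25}, which extends \cite{CN12} to this setting.

\begin{Thm}\label{thm:deng}
(Deng) Given $K$ and $N$, there are $C,\alpha,r_0>0$ such that for every unit speed geodesic $c:[-1,1]\to X$ in an $\RCD(K,N)$ space, every $r<r_0$ and every $|t|\leq1/2$, the pointed Gromov--Hausdorff distance between $(B_r(c(0)),c(0))$ and $(B_r(c(t)),c(t))$ is at most $Cr|t|^\alpha$.
\end{Thm}

\subsection{Equivariant Gromov--Hausdorff convergence}

Suppose the proper spaces $(X_i,p_i)$ converge to $(X,p)$. For isometries $g_i$ of $X_i$ and $g$ of $X$, we write $g_i\to g$ if $g_ix_i\to gx$ whenever $x_i\to x$. This is compatible with products and inverses.

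Closed groups $\Gamma_i\leq\iso(X_i)$ \textit{converge} to a closed group $G\leq\iso(X)$ if every element of $G$ is a limit of elements of $\Gamma_i$, and every sequence $g_i\in\Gamma_i$ with $|g_i|_{p_i}$ bounded subconverges to an element of $G$. In that case there are \textit{approximations} $\psi_i:\Gamma_i\to G\cup\{\ast\}$ such that, along any subsequence, $g_i\to g$ if and only if $\psi_i(g_i)\to g$. By \cite[Section 3]{FY92}, every sequence $\Gamma_i$ has a convergent subsequence, and along it $X_i/\Gamma_i\to X/G$.

The next fact follows from the splitting theorem by lifting lines; see \cite[Section 2.4]{DSZZ23}.

\begin{Pro}\label{pro:lift}
Suppose $(X_i,p_i,\Gamma_i)\to(Y,y,G)$, where $X_i$ is $\RCD(K_i,N)$ and $K_i\to0$. If $Y/G$ splits off a factor $\R^k$, then $Y=\R^k\times Y'$, and $G$ acts by isometries of the form $\mathrm{Id}\times g'$.
\end{Pro}

Almost homomorphisms into compact Lie groups are close to homomorphisms \cite{GKR74}. We use this in the form of \cite{MRW08,H16}.

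\begin{Thm}\label{thm:hom}
(Grove--Karcher--Ruh, Mazur--Rong--Wang, Harvey) Suppose that $(X_i,p_i,H_i)\to(Y,y,G)$, where the groups $H_i$ are finite, the orbits $H_ip_i$ have uniformly bounded diameter, and $G$ is a Lie group. Then for large $i$ the approximations $\psi_i:H_i\to G$ can be taken to be homomorphisms.
\end{Thm}

We also need the structure theorem for approximate groups, with the rank of the nilprogression equal to the dimension of the Lie model \cite[Sections 8 and 9]{BGT12}, \cite{Z24}. It is formulated for equivariant convergence in \cite[Section 2.2]{W26}; a sharp finitary version is in \cite{TT24}. We state only the part we use.

\begin{Thm}\label{thm:bgt}
(Breuillard--Green--Tao, Zamora) Suppose $(X_i,p_i,\Gamma_i)\to(X,p,G)$, where the groups $\Gamma_i$ are discrete and $G$ is a Lie group of dimension $a$. Then, along a subsequence, there are subgroups $H_i\trianglelefteq\Gamma_i'\leq\Gamma_i$ and an open neighborhood $U$ of $e$ in $G$ such that:
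\begin{itemize}
\item The groups $H_i$ are finite and form a small sequence.
\item $\Gamma_i'/H_i$ is $a$-nilpotent.
\item $\psi_i^{-1}(U)\subset\Gamma_i'$.
\end{itemize}
\end{Thm}

\subsection{$\delta$-splittings}

At most points, a Euclidean factor persists to all smaller scales. This is standard, and we recall the argument.

\begin{Lem}\label{lem:persist}
Let $(Z_i,d_i,\mu_i,z_i)$ be $\RCD(K_i,N)$ spaces, with $K_i\to0$, that converge to $(\R^k,0)$. There are Borel sets $P_i\subset B_1(z_i)$ with $\mu_i(P_i)/\mu_i(B_1(z_i))\to1$ such that if $x_i\in P_i$ and $\rho_i\to0$, then every subsequential limit of $(\rho_i^{-1}Z_i,x_i)$ splits off $\R^k$.
\end{Lem}

\begin{proof}
By \cite[Section 3.1]{BPS23} (see also \cite[Section 2.5]{DSZZ23}), there are uniformly Lipschitz harmonic maps $u^i:B_3(z_i)\to\R^k$ for which the average over $B_2(z_i)$ of
\[ f_i:=\sum_{b,c}\big|\langle\nabla u^i_b,\nabla u^i_c\rangle-\delta_{bc}\big|+\sum_b|\mathrm{Hess}\,u^i_b|^2 \]
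is at most $\eta_i^2$, where $\eta_i\to0$. Let $P_i$ be the set of $x\in B_1(z_i)$ such that $f_i$ has average $\leq\eta_i$ on $B_r(x)$ for all $r\leq1$. The weak type maximal inequality gives the measure bound. For $x_i\in P_i$, the maps $\rho_i^{-1}(u^i-u^i(x_i))$ satisfy the same bounds on all balls of radius $\leq1/\rho_i$ about $x_i$ in $\rho_i^{-1}Z_i$. By the converse statement in the same references, the limits split off $\R^k$.
\end{proof}

\subsection{Group Theory}

The first lemma is the classical pigeonhole argument of Margulis.

\begin{Lem}\label{lem:pigeon}
Let $S\ni e$ be a symmetric generating set of $\Gamma$, and let $\Gamma'\leq\Gamma$. If $S^M$ meets at most $M$ left cosets of $\Gamma'$, then $[\Gamma:\Gamma']\leq M$, and $\Gamma'$ is generated by $\Gamma'\cap S^{2M}$.
\end{Lem}

\begin{proof}
The sets $S^j\Gamma'$ increase with $j$, so $S^{j+1}\Gamma'=S^j\Gamma'$ for some $j<M$. Then $S^j\Gamma'=\Gamma$. The last claim is Schreier's Lemma, applied with coset representatives in $S^{M-1}$.
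\end{proof}

The second lemma removes bounded factors from a central series (compare \cite[Section 2.8]{DSZZ23}).

\begin{Lem}\label{lem:factors}
Suppose $\Gamma$ has a central series with $\ell$ cyclic factors and $s$ further factors of order $\leq M$. Then $\Gamma$ has an $\ell$-nilpotent subgroup of index $\leq C(\ell,s,M)$.
\end{Lem}

\begin{proof}
We first claim that if $F\trianglelefteq\Gamma$ has order $\leq q$ and $\Gamma/F$ is $\ell$-nilpotent, then $\Gamma$ has an $\ell$-nilpotent subgroup of index $\leq C(\ell,q)$. For $\ell=0$, take the trivial subgroup. For $\ell>0$, replace $\Gamma$ by the centralizer of $F$, which has index $\leq q!$, and replace $F$ by its center. So we may assume $F$ is central.

Let $uF$ generate the lowest factor of the series of $\Gamma/F$. For $\gamma\in\Gamma$ we have $[\gamma,u]\in F$, and hence $[\gamma,u^{|F|}]=[\gamma,u]^{|F|}=e$. Thus $B:=\langle u^{|F|}\rangle$ is central. The normal subgroup $\langle F,u\rangle/B$ of $\Gamma/B$ has order $\leq q^2$, and the quotient by it is $(\ell-1)$-nilpotent. By induction, $\Gamma/B$ has an $(\ell-1)$-nilpotent subgroup of bounded index. Its preimage proves the claim.

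The lemma follows by induction on $\ell+s$. Apply the induction hypothesis to the quotient of $\Gamma$ by the lowest factor, and take the preimage. If that factor is one of the $\ell$ cyclic ones, we are done. Otherwise apply the claim.
\end{proof}

The third lemma is a variant of Bogolyubov's argument (see \cite[Chapter 4]{TV06}).

\begin{Lem}\label{lem:bogo}
Let $H$ be a finite abelian group, and let $|\cdot|:H\to[0,\infty)$ be symmetric and subadditive, with $|e|=0$. Write $A_r:=\{h\in H\mid|h|<r\}$. Let $g\in H$ satisfy $s:=|g|>0$ and $\#A_{s/2}\leq C\,\#A_{s/8}$. Then there is a character $\chi:H\to U(1)$ such that
\[ |\chi(g)-1|\geq1\qquad\text{and}\qquad|\chi(h)-1|\leq C'|h|/s\ \text{ for all }h\in H, \]
where $C'$ depends only on $C$.
\end{Lem}

\begin{proof}
Let $f$ be the multiple of $h\mapsto\max\{0,1-4|h|/s\}$ with $\sum_hf(h)=1$. It is symmetric and supported in $A_{s/4}$, and the multiplying factor is at most $2/\#A_{s/8}$. The numbers $\hat f(\chi):=\sum_hf(h)\chi(h)$ are real. Since $f*f$ has sum $1$ and is supported in $A_{s/2}$, Plancherel's identity and the Cauchy--Schwarz inequality give
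\[ \sum_\chi\hat f(\chi)^2\leq\frac{2\,\#H}{\#A_{s/8}},\qquad\sum_\chi\hat f(\chi)^4=\#H\sum_h(f*f)(h)^2\geq\frac{\#H}{\#A_{s/2}}. \]
Put $\theta:=(8C)^{-1/2}$. Then the characters with $|\hat f(\chi)|<\theta$ account for at most a quarter of $\sum_\chi\hat f(\chi)^4$.

The function $f*f*f*f$ is supported in $A_s$, so it vanishes at $g$. Therefore $\sum_\chi\hat f(\chi)^4\,\mathrm{Re}\,\chi(g)=0$. As $\frac34\cdot\frac12>\frac14$, some $\chi$ with $|\hat f(\chi)|\geq\theta$ has $\mathrm{Re}\,\chi(g)\leq1/2$, that is, $|\chi(g)-1|\geq1$. For this $\chi$ and any $h\in H$,
\[ \theta|\chi(h)-1|\leq\sum_{h'\in H}|f(hh')-f(h')|\leq2\,\#A_{s/4}\cdot\frac{4|h|}{s}\cdot\frac{2}{\#A_{s/8}}\leq\frac{16C|h|}{s}.\qedhere \]
\end{proof}

\section{Nilpotent groups of isometries}\label{sec:nil}

Here $Y$ is an $\RCD(K,N)$ space. The two lemmas below are likely known to experts, and we include their proofs.

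\begin{Lem}\label{lem:faithful}
Let $G\leq\iso(Y)$ be a compact group whose identity component is a torus $T$. Then $G$ acts faithfully on the orbit $Gw$ for almost every $w\in Y$. In particular, $T$ has trivial stabilizer at almost every point.
\end{Lem}

\begin{proof}
The centralizer $Z$ of $T$ in $G$ is a finite union of cosets $zT$. For each such $z$ and each $m\geq1$, the equation $(zt)^m=z^mt^m=e$ has finitely many solutions $t\in T$. So $Z$ has only countably many torsion elements. By Theorem \ref{thm:isometries}(1), almost every $w$ is moved by all the non-trivial ones.

For such $w$, let $F$ be the kernel of the action on $Gw$. The compact Lie group $F\cap T$ has no torsion, so it is trivial. Hence $F$ is finite, and it commutes with $T$ because both groups are normal. Thus $F$ consists of torsion elements of $Z$ that fix $w$, and $F=\{e\}$.

For the last claim, apply this to $T$ and note that in an abelian group the stabilizer of $w$ fixes the whole orbit.
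\end{proof}

\begin{Lem}\label{lem:dimension}
If $G\leq\iso(Y)$ is closed, connected and nilpotent, then $\dim G\leq\dim Y$.
\end{Lem}

\begin{proof}
Set $a:=\dim G$ and $k:=\dim Y$. All compact subgroups of a connected nilpotent Lie group lie in one central torus. So by Lemma \ref{lem:faithful} there is a $k$-regular point $y$ with trivial stabilizer. The sets $U_r:=G(y,r)$ are compact neighborhoods of $e$ that shrink to $\{e\}$, and $U_r^j\subset U_{jr}$. Let $\mathrm{vol}$ be a left Haar measure.

Fix a norm on the Lie algebra for which $\exp$ is an embedding on the ball $\mathcal B_3$ of radius $3$. Choose $r_1$ with $U_{r_1}\subset\exp(\mathcal B_1)$. Let $g=\exp(v)\in U_{r_1/j}$, with $v\in\mathcal B_1$. Then $g,\dots,g^j\in\exp(\mathcal B_1)$, so by induction $v,2v,\dots,jv\in\mathcal B_1$. Hence $U_{r_1/j}\subset\exp(\mathcal B_{1/j})$, and
\[ \mathrm{vol}(U_r)\leq Cr^a\quad\text{for small }r. \]

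Now fix an integer $J\geq2$. Since $y$ is $k$-regular, for all small $r$ the closed ball of radius $Jr$ about $y$ is covered by at most $C(k)J^k$ balls of radius $r/2$. So $U_{Jr}$ is covered by as many left translates of $U_r$. Iterating from a fixed small $r_2$, we get
\[ \mathrm{vol}(U_{J^{-l}r_2})\geq(C(k)J^k)^{-l}\,\mathrm{vol}(U_{r_2}). \]
Letting $l\to\infty$, the two estimates give $J^a\leq C(k)J^k$. As $J$ is arbitrary, $a\leq k$.
\end{proof}

\section{Proof of main displacement estimates}\label{sec:disp}

Let $H\leq\iso(X)$ be finite, and let $\chi:H\to U(1)$ be a non-trivial character. The scale at which $\chi$ becomes visible from $x$ is
\[ r_\chi(x):=\min\{|h|_x\mid h\in H,\ |\chi(h)-1|\geq1\}. \]
Every non-trivial subgroup of $U(1)$ contains an element $\zeta$ with $|\zeta-1|\geq\sqrt3$, so this is well defined. The function $r_\chi$ is $2$-Lipschitz.

\begin{Lem}\label{lem:character}
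Given $K$ and $N$, there are $\tau>0$ and $\Lambda_0\geq1$ such that the following holds. Let $H$ be a finite group of isometries of an $\RCD(K,N)$ space $X$, let $\chi$ be a non-trivial character of $H$, and let $\sigma:[-1,1]\to X$ be a horizontal unit speed geodesic. Then
\[ r_\chi(\sigma(0))\leq\Lambda_0\,r_\chi(\sigma(t))\qquad\text{for }|t|\leq\tau. \]
\end{Lem}

\begin{proof}
Otherwise there are $X_i,H_i,\chi_i,\sigma_i$ and $t_i\to0$ with
\[ r_{\chi_i}(\sigma_i(0))>i\cdot r_{\chi_i}(\sigma_i(t_i)). \]
By Theorem \ref{thm:isometries}(2), we may assume $H_i$ preserves the measure. The Lipschitz bound forces $r_{\chi_i}(\sigma_i(0))\to0$. So $s_i:=r_{\chi_i}(\sigma_i(0))/\sqrt i$ is positive, tends to $0$, and satisfies
\begin{equation}\label{eq:scales}
r_{\chi_i}(\sigma_i(0))/s_i\to\infty,\qquad r_{\chi_i}(\sigma_i(t_i))/s_i\to0.
\end{equation}

Let $H_i$ act on $X_i\times\CC$ by $h(x,v):=(hx,\chi_i(h)v)$, and set $W_i:=(X_i\times\CC)/H_i$. By Theorem \ref{thm:isometries}, both $W_i$ and $X_i/H_i$ are $\RCD(K,N+2)$ spaces. The zero section $(X_i\times\{0\})/H_i\subset W_i$ is an isometric copy of $X_i/H_i$. Hence $c_i(t):=[\sigma_i(t),0]$ is a geodesic in both spaces.

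Pass to a subsequence along which all the limits below exist. Let $(W,o)$ and $(Q,o)$ be the limits of $s_i^{-1}W_i$ and of its zero section, based at $c_i(0)$. Let $(W',o')$ and $(Q',o')$ be the corresponding limits based at $c_i(t_i)$. Theorem \ref{thm:deng}, applied with $r=Rs_i$ for each fixed $R$, gives pointed isometries
\begin{equation}\label{eq:same}
(W,o)\cong(W',o'),\qquad(Q,o)\cong(Q',o').
\end{equation}

\medskip\noindent\textbf{Step 1:} $W=Q\times\CC$.

Consider the limit of $H_i$ acting on $s_i^{-1}(X_i\times\CC)$, based at $(\sigma_i(0),0)$. Its elements have the form $(g,\zeta)$ with $\zeta\in U(1)$. Let $h_i\to(g,\zeta)$. For each fixed $j$ we have $|h_i^j|_{\sigma_i(0)}=O(s_i)$, so \eqref{eq:scales} gives $|\chi_i(h_i)^j-1|<1$ for large $i$. Thus $|\zeta^j-1|\leq1$ for all $j$, and $\zeta=1$. The limit group therefore acts trivially on $\CC$.

\medskip\noindent\textbf{Step 2:} If $o'$ is a midpoint of $w_1,w_2\in W'$, then $w_1,w_2\in Q'$.

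Let $(Y\times\CC,(y,0),G)$ be the limit based at $(\sigma_i(t_i),0)$. Then $W'=(Y\times\CC)/G$ and $Q'=(Y\times\{0\})/G$. By \eqref{eq:scales}, $G$ contains an element $(g,\zeta)$ with $gy=y$ and $\zeta\neq1$.

Choose lifts $(y_j,v_j)$ of $w_j$ at distance $d(w_j,o')$ from $(y,0)$. Then $(gy_2,\zeta v_2)$ is another such lift of $w_2$. The projection to $W'$ is $1$-Lipschitz, so $(y,0)$ is a midpoint between $(y_1,v_1)$ and each of these two lifts of $w_2$. Midpoints in a product project to midpoints in the factors. Therefore $v_2=-v_1=\zeta v_2$, and $v_1=v_2=0$.

\medskip
Let $m$ be the largest integer for which $(\R^m,0)$ embeds isometrically in $(Q,o)$. It exists because $Q$ is doubling. By Step 1 and \eqref{eq:same}, $(\R^{m+2},0)$ embeds isometrically in $(W',o')$. By Step 2, the image lies in $Q'$. Since $(Q',o')\cong(Q,o)$, this contradicts the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
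Put $x:=\sigma(s)$ and $y:=\sigma(t)$, and fix $h\in H$. We may assume that $\sigma$ has length $\ell>0$ and that $|h|_x>0$. If $|h|_x\geq4L$, then $|h|_y\geq|h|_x-2L\geq|h|_x/2$. So we may also assume $|h|_x<4L$. As $\sigma$ is horizontal for every subgroup of $H$, we can replace $H$ by $\langle h\rangle$.

The space $(\delta\ell)^{-1}X$ is $\RCD(KL^2,N)$. In it, each point of $\sigma([\delta,1-\delta])$ is the center of a subsegment of $\sigma$ of length $2$. Applying Lemma \ref{lem:character} at most $\lceil1/(\delta\tau)\rceil$ times, we find $\Lambda_1(K,N,L,\delta)$ such that
\[ r_\chi(x)\leq\Lambda_1r_\chi(y)\quad\text{for every non-trivial character }\chi. \]

The ball of radius $|h|_x/2$ about $x$ is covered by $C(K,N,L)$ balls of radius $|h|_x/16$. If $h_1x$ and $h_2x$ lie in the same one of these, then $|h_1^{-1}h_2|_x<|h|_x/8$. So Lemma \ref{lem:bogo} applies to the function $|\cdot|_x$ and the element $h$. The character $\chi$ that it provides satisfies $r_\chi(x)\geq|h|_x/C'$ and $r_\chi(y)\leq|h|_y$. Hence $|h|_x\leq C'\Lambda_1|h|_y$.
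\end{proof}

For a finite group $H\leq\iso(X)$, the quantity $\|h\|^H_x$ depends only on the image of $x$ in $\bar X:=X/H$. Call $x,y\in\bar X$ \textit{$\Lambda$-comparable} if
\[ \Lambda^{-1}\|h\|^H_y\leq\|h\|^H_x\leq\Lambda\|h\|^H_y\quad\text{for all }h\in H. \]
This is a closed relation, and it is preserved by the normalizer of $H$.

A geodesic $\bar\sigma:[0,1]\to\bar X$ has a horizontal lift $\sigma$. Apply Theorem \ref{thm:harnack} to each translate of $\sigma$ by an element of $H$. This shows that, if $\bar\sigma$ has length $\leq L$, then any two points of $\bar\sigma([\delta,1-\delta])$ are $\Lambda(K,N,L,\delta)$-comparable.

The next lemma allows two unrelated measures. This is what makes an invariant measure for the normalizer unnecessary.

\begin{Lem}\label{lem:pairs}
Given $K$, $N$ and $\theta>0$, there is $\Lambda\geq1$ such that the following holds. Let $X$ be an $\RCD(K,N)$ space and $H\leq\iso(X)$ a finite group. Let $\mu_1,\mu_2$ be two measures that make $\bar X$ an $\RCD(K,N)$ space, and let $B^1,B^2\subset\bar X$ be unit balls whose centers are at distance $\leq1$. Then the pairs in $B^1\times B^2$ that are not $\Lambda$-comparable form a set of $(\mu_1\times\mu_2)$-measure at most $\theta\mu_1(B^1)\mu_2(B^2)$.
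\end{Lem}

\begin{proof}
For $\delta\in(0,1/3)$, write $x\rightsquigarrow y$ if some geodesic $\alpha:[0,1]\to\bar X$ has $\alpha(0)=x$ and $\alpha(1-\delta)=y$. This relation is closed.

Fix $x\in B^1$. Let $A$ be the set of points $\alpha(1-\delta)$, where $\alpha$ runs over the geodesics from $x$ to the closure of $B^2$. These geodesics have length $\leq3$, so $A$ lies in the closed ball $B^+$ of radius $1+3\delta$ concentric with $B^2$. If $\delta$ is small in terms of $K,N,\theta$, then Theorem \ref{thm:volume} gives
\[ \mu_2(B^2\setminus A)\leq\mu_2(B^+)-\mu_2(A)\leq\tfrac\theta2\mu_2(B^2). \]
The same holds with the two indices exchanged. By Fubini's Theorem, outside a set of the allowed measure, the pairs $(x,y)\in B^1\times B^2$ satisfy both $x\rightsquigarrow y$ and $y\rightsquigarrow x$.

Take such a pair, and let $\alpha$ and $\beta$ be geodesics witnessing the two relations. Both have length $\leq5$. If we replace the part of $\beta$ between $y$ and $x$ by the reverse of the part of $\alpha$ between $x$ and $y$, the result is still a geodesic. So we may assume that
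\[ z:=\alpha\big(\tfrac{1-\delta}2\big)=\beta\big(\tfrac{1-\delta}2\big). \]
Then $y,z\in\alpha([\delta,1-\delta])$ and $x,z\in\beta([\delta,1-\delta])$. Hence $x$ and $y$ are $\Lambda(K,N,5,\delta)^2$-comparable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normalizer}]
Let $\pi:X\to\bar X$ be the projection, $\mu:=\pi_*\mm$, and $B:=B_1(\pi(p))$. Take $\theta<1/4$, to be chosen, and let $\Lambda_2$ be given by Lemma \ref{lem:pairs}. For $x\in B$, let $R_x$ be the set of points of $B$ that are $\Lambda_2$-comparable to $x$. Define
\[ \bar E:=\{x\in B\mid\mu(R_x)\geq\mu(B)/2\},\qquad E:=B_1(p)\cap\pi^{-1}(\bar E). \]
Lemma \ref{lem:pairs} with $\mu_1=\mu_2=\mu$ gives $\mu(B\setminus\bar E)\leq2\theta\mu(B)$. Since $\pi^{-1}(B)\subset B_2(p)$, we get
\[ \mm(B_1(p)\setminus E)\leq2\theta\,\mm(B_2(p))\leq\eta\,\mm(B_1(p)), \]
provided $\theta$ is small in terms of $K,N,\eta$.

Let $\gamma$ be as in the statement, and let $x\in\bar E$. The map $\gamma$ induces an isometry $\bar\gamma$ of $\bar X$, so the measure $\bar\gamma_*\mu$ also makes $\bar X$ an $\RCD(K,N)$ space. With respect to $\mu\times\bar\gamma_*\mu$, the set $R_x\times\bar\gamma R_x$ fills at least a quarter of $B\times\bar\gamma B$. By Lemma \ref{lem:pairs}, it contains a $\Lambda_2$-comparable pair $(y,\bar\gamma y')$. Consecutive terms of the sequence $x,\,y,\,\bar\gamma y',\,\bar\gamma x$ are then $\Lambda_2$-comparable. So $x$ and $\bar\gamma x$ are $\Lambda_2^3$-comparable.
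\end{proof}

\section{Re-scaling Lemma}\label{sec:rescale}

\begin{Lem}\label{lem:zoom}
Let $(X_i,d_i,\mm_i,p_i)$ be $\RCD(K,N)$ spaces that converge in the measured Gromov--Hausdorff sense to $(Y,d,\nu,y)$, and set $k:=\dim Y$. Let $E_i$ be a substantial sequence. Along a subsequence, the following hold.
\begin{enumerate}
\item There is a set of positive measure in $Y$ all of whose points are limits of sequences $w_i\in E_i$.
\item For any small sequence $H_i\leq\iso(X_i)$, there are $q_i\in E_i$ and $\lambda_i\to\infty$ such that $(\lambda_iX_i,q_i)\to(\R^k,0)$ and, with respect to these pointed spaces, $H_i$ is small and $E_i\cap B_{1/\lambda_i}(q_i)$ is substantial.
\end{enumerate}
\end{Lem}

\begin{proof}
Along a subsequence, the measures $\mm_i|_{E_i}$ converge weakly to $f\nu$, where $0\leq f\leq1$ and $\int f\,d\nu>0$. Let $w$ be a $k$-regular Lebesgue point of $f$ with $f(w)>0$. Such points form a set of positive measure. Spheres are null, so for $q_i\to w$ and $r>0$ we have
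\[ \frac{\mm_i(E_i\cap B_r(q_i))}{\mm_i(B_r(q_i))}\longrightarrow\frac1{\nu(B_r(w))}\int_{B_r(w)}f\,d\nu. \]
The right hand side exceeds $f(w)/2$ for small $r$. Thus $q_i$ can be chosen in $E_i$, which proves (1).

By a diagonal argument, if $\lambda_i\to\infty$ slowly enough, then $(\lambda_iX_i,q_i)\to(\R^k,0)$, the ratio on the left is at least $f(w)/2$ for $r=1/\lambda_i$, and
\[ \lambda_i\sup\{|h|_x\mid h\in H_i,\ x\in B_3(p_i)\}\to0. \]
This proves (2).
\end{proof}

\section{Proof of the Induction Theorem}\label{sec:ind}

By Theorem \ref{thm:limits}, $k\leq n$. We prove Theorem \ref{thm:induction} by reverse induction on $k$, passing to subsequences freely. If $H_i$ is trivial along a subsequence, we take $s=0$. So assume every $H_i$ is non-trivial. Step 2 shows that this forces $k<n$, which also settles the base case.

\medskip\noindent\textbf{Step 1:} Choice of base points.

Since $H_i$ is small, the $\RCD(K_i,N)$ spaces $X_i/H_i$ converge to $(\R^k,0)$. Let $P_i\subset X_i/H_i$ be given by Lemma \ref{lem:persist}. For large $i$, the preimage of the unit ball of $X_i/H_i$ lies in $B_2(p_i)$. So the points of $B_1(p_i)$ that do not project into $P_i$ have measure $o(\mm_i(B_1(p_i)))$.

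For $c>0$, let $E_i^-$ be the set of $x\in E_i$ such that $\mm_i(E_i\cap B_r(x))<c\,\mm_i(B_r(x))$ for some $r\leq1$. By the Vitali covering lemma, $E_i^-$ is covered by countably many of these balls $B_{r_j}(z_j)$, with the balls $B_{r_j/5}(z_j)$ disjoint. Hence
\[ \mm_i(E_i^-)\leq c\sum_j\mm_i(B_{r_j}(z_j))\leq c\,C(N)\,\mm_i(B_1(p_i)). \]
Fix $c$ so small that $E_i\setminus E_i^-$ is substantial. Fixed point sets are null, so for large $i$ we can choose $x_i\in E_i\setminus E_i^-$ that projects into $P_i$ and is not fixed by $H_i$. Then
\[ \rho_i:=\max_{h\in H_i}|h|_{x_i} \]
is positive and tends to $0$.

From now on we work in the pointed spaces $(\rho_i^{-1}X_i,x_i)$, and we replace $E_i$ by its intersection with the new unit ball. By the choice of $x_i$, this sequence is substantial. Condition \eqref{eq:lip} is scale invariant, so it still holds.

\medskip\noindent\textbf{Step 2:} The limit at the scale of the orbit.

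We may assume that $(\rho_i^{-1}X_i,x_i,H_i)\to(Y,y,G)$, and that the normalized measures converge. The space $Y$ is $\RCD(0,N)$, and $k':=\dim Y\leq n$. Since $\max_{g\in G}|g|_y=1$, the group $G$ is a non-trivial compact Lie group.

By the choice of $P_i$, the quotient $Y/G$ splits off $\R^k$. By Proposition \ref{pro:lift}, $Y=\R^k\times Y'$ with $G$ acting only on $Y'$. In particular $Y'$ is not a point, so $k'>k$ by Theorem \ref{thm:limits}(2).

By Theorem \ref{thm:hom}, we can take the approximations $\psi_i:H_i\to G$ to be homomorphisms. Their images converge to $G$ in the Hausdorff sense. By Jordan's Theorem, there is $J$ such that every finite subgroup of $G$ has an abelian subgroup of index $\leq J$. So the $J!$-th powers of the elements of $\psi_i(H_i)$ commute with each other, and by density the same holds in $G$. Every element of $T:=G_0$ is a $J!$-th power, so $T$ is a torus.

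Let $a:=\dim T$. Lemma \ref{lem:dimension}, applied to the group generated by $T$ and the translations of $\R^k$, gives
\[ a\leq k'-k. \]
Set
\[ L_i:=\psi_i^{-1}(T),\qquad H_i':=\ker\psi_i. \]
Both are normal in $H_i$, and $[H_i:L_i]\leq[G:T]$. The quotient $L_i/H_i'$ is isomorphic to a finite subgroup of $T$, so it is abelian and generated by $a$ elements. The sequence $H_i'$ is small at the present scale.

\medskip\noindent\textbf{Step 3:} For large $i$, every $\varphi\in\AAA_i$ preserves $H_i'$ and $L_i$.

By Lemmas \ref{lem:faithful} and \ref{lem:zoom}(1), there are points $w_i\in E_i$ converging to a point $w$ such that $G$ acts faithfully on $Gw$. The function $\|g\|:=\|g\|^G_w$ is continuous, symmetric, subadditive and conjugation invariant, and it vanishes only at $e$. So it defines a bi-invariant metric that induces the topology of $G$. The orbits $H_iw_i$ converge to $Gw$, and therefore
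\[ \max_{h\in H_i}\Big|\,\|h\|^{H_i}_{w_i}-\|\psi_i(h)\|\,\Big|\to0. \]

Choose $\delta>0$ such that $\{g\in G\mid\|g\|\leq\delta\}$ lies in $T$ and contains no non-trivial subgroup. Put $\beta:=\delta/(8\Lambda)$. By \eqref{eq:lip} at $w_i$, for large $i$, all $\varphi\in\AAA_i$ and all $h\in H_i$ we have
\begin{equation}\label{eq:equi}
\|\psi_i(h)\|\leq\beta\quad\Longrightarrow\quad\|\psi_i(\varphi(h))\|\leq\delta/4.
\end{equation}
It follows that the subgroup $\psi_i(\varphi(H_i'))$ is trivial. Hence $\varphi$ preserves $H_i'$.

For large $i$, the group $\psi_i(L_i)$ is $\beta/3$-dense in $T$. As $T$ is connected, any two of its points are joined by a finite chain with steps $\leq\beta/3$. Moving the inner points of such chains into $\psi_i(L_i)$, we see that $L_i$ is generated by its elements $h$ with $\|\psi_i(h)\|\leq\beta$. By \eqref{eq:equi}, $\varphi$ maps these into $L_i$. Hence $\varphi$ preserves $L_i$.

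\medskip\noindent\textbf{Step 4:} The elements of $\AAA_i$ induce boundedly many automorphisms of $L_i/H_i'$.

Choose $D_i\subset L_i$ such that $\psi_i(D_i)$ is $\beta$-dense in $T$ and $\#D_i\leq M_0$, with $M_0$ independent of $i$. Partition $T$ into $M_1$ cells of diameter $\leq\delta/2$.

Let $\varphi,\varphi'\in\AAA_i$ be such that $\psi_i(\varphi(b))$ and $\psi_i(\varphi'(b))$ lie in the same cell for each $b\in D_i$. Any $h\in L_i$ can be written as $bh'$ with $b\in D_i$ and $\|\psi_i(h')\|\leq\beta$. So \eqref{eq:equi} gives
\[ \big\|\psi_i(\varphi(h))\,\psi_i(\varphi'(h))^{-1}\big\|\leq\frac\delta2+\frac\delta4+\frac\delta4=\delta. \]
Since $T$ is abelian, $h\mapsto\psi_i(\varphi(h))\psi_i(\varphi'(h))^{-1}$ is a homomorphism $L_i\to T$. By the choice of $\delta$, it is trivial. Thus $\varphi$ and $\varphi'$ agree on $L_i/H_i'$, and there are at most $M_1^{M_0}$ induced automorphisms.

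\medskip\noindent\textbf{Step 5:} The induction hypothesis applies to $H_i'$.

The elements of $H_i$ normalize $H_i'$ and move $x_i$ by at most $1$. Apply Corollary \ref{cor:normalizer} to $H_i'$ with $\eta=c/2$. We obtain $\Lambda'$ and a substantial sequence $E_i'\subset E_i$ such that for $x\in E_i'$ and $h\in H_i'$,
\[ \|h\|^{H_i}_x=\max_{\gamma\in H_i}\|h\|^{H_i'}_{\gamma x}\leq\Lambda'\|h\|^{H_i'}_x. \]
For such $x$ and $h$, and for $\varphi\in\AAA_i$, it follows that
\[ \|\varphi(h)\|^{H_i'}_x\leq\|\varphi(h)\|^{H_i}_x\leq\Lambda\|h\|^{H_i}_x\leq\Lambda\Lambda'\|h\|^{H_i'}_x. \]

Now apply Lemma \ref{lem:zoom}(2) to $H_i'$ and $E_i'$. The re-scaled spaces converge to $(\R^{k'},0)$, and the groups $H_i'$, with the restrictions of the elements of $\AAA_i$, satisfy the hypotheses of Theorem \ref{thm:induction}. Since $k'>k$, we get a chain for $H_i'$ with at most $n-k'$ stages and $\sum_ja_j\leq n-k'$.

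Placing $H_i\trianglerighteq L_i\trianglerighteq H_i'$ in front of this chain adds one stage, and adds $a\leq k'-k$ to the sum. This completes the proof of Theorem \ref{thm:induction}.\qed

\section{Completing a ball}\label{sec:ball}

We use the following case of the time change formula of \cite{HS22}.

\begin{Thm}\label{thm:hs}
(Han--Sturm) Let $(X,d,\mm)$ be an $\RCD(K,N)$ space with $N\geq2$, and let $w$ be a bounded Lipschitz function with bounded Laplacian. Let $d^w$ be the length metric obtained by weighting lengths by $e^w$. If
\[ K'\leq e^{-2w}\big[K-(N-2)(N-1)|\nabla w|^2-\Delta w\big]\quad\mm\text{-a.e.}, \]
then $(X,d^w,e^{2w}\mm)$ is an $\RCD(K',N+1)$ space.
\end{Thm}

Conformal completions of balls are familiar from local Ricci flow constructions (see \cite{ST21}). Changing the measure as well lets us keep a lower Ricci curvature bound.

\begin{Lem}\label{lem:ball}
Given $K$ and $N$, there is $K'$ such that the following holds. For every pointed $\RCD(K,N)$ space $(X,d,\mm,p)$ there are an open set $\Omega$ with $B_{1/4}(p)\subset\Omega\subset B_1(p)$, a metric $d'$ on $\Omega$ inducing its topology, and a measure $\mm'$, such that:
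\begin{itemize}
\item $(\Omega,d',\mm')$ is an $\RCD(K',N+1)$ space with $\dim\Omega=\dim X$.
\item For $r\leq1/4$, the ball $B_r(p)$ is the same set for $d$ and for $d'$.
\end{itemize}
\end{Lem}

\begin{proof}
By \cite[Lemma 3.1]{MN19}, there is an $L$-Lipschitz function $\phi:X\to[0,1]$, equal to $1$ on $B_{1/4}(p)$ and supported in $B_{1/2}(p)$, with $|\Delta\phi|\leq L$. Here $L=L(K,N)$. For $j\geq1$, put $\phi_j:=\phi+1/j$ and $w_j:=-\log\phi_j$. By the chain rule, the right hand side in Theorem \ref{thm:hs} equals
\[ K\phi_j^2-\big((N-2)(N-1)+1\big)|\nabla\phi|^2+\phi_j\Delta\phi. \]
This is bounded below by some $K'(K,N)$. So $X_j:=(X,d^{w_j},\phi_j^{-2}\mm)$ is $\RCD(K',N+1)$ for all $j$.

Let $\Omega$ be the component of $\{\phi>0\}$ that contains $p$. Let $d'$ be the length metric on $\Omega$ with weight $1/\phi$, and let $\mm':=\phi^{-2}\mm$. The function $\log\phi_j$ is $L$-Lipschitz for $d^{w_j}$, and $\log\phi$ is $L$-Lipschitz for $d'$. Hence $\phi\geq e^{-LR}$ on the $d'$-ball of radius $R$ about $p$, which shows that $(\Omega,d')$ is proper.

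Likewise, for large $j$ we have $\phi\geq e^{-LR}/2$ on the $d^{w_j}$-ball of radius $R$ about $p$. This ball is connected, so it lies in $\Omega$. On these sets $\phi_j/\phi\to1$ uniformly. Therefore $(X_j,p)$ converges to $(\Omega,d',\mm',p)$ in the measured Gromov--Hausdorff sense, and the limit is $\RCD(K',N+1)$.

Finally, $d'\geq d$, and $\phi=1$ on $B_{1/4}(p)$. This gives the claim about balls. It also shows that the two spaces are isomorphic on $B_{1/8}(p)$, so they have the same rectifiable dimension.
\end{proof}

\section{Proof of Main Theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is enough to find an $n$-nilpotent subgroup of bounded index, since its normal core has the same properties. Suppose this is impossible. Then, for some fixed $n$, there are pointed $\RCD(K,N)$ spaces $(X_i,d_i,\mm_i,p_i)$ of rectifiable dimension $n$ and discrete groups $\Gamma_i\leq\iso(X_i)$ such that:
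\begin{itemize}
\item $\Gamma_i$ is generated by $\Gamma_i(p_i,\varepsilon_i)$, where $\varepsilon_i\to0$.
\item $\Gamma_i$ has no $n$-nilpotent subgroup of index $\leq i$.
\end{itemize}
We pass to subsequences freely. We may assume $(X_i,p_i,\Gamma_i)\to(X,p,G)$. By Theorems \ref{thm:limits} and \ref{thm:isometries}, $G$ is a Lie group. Let $a:=\dim G$, and let $H_i\trianglelefteq\Gamma_i'$ and $U$ be given by Theorem \ref{thm:bgt}.

By Theorem \ref{thm:isometries}(2), we may replace $\mm_i$ by an $H_i$-invariant measure. This does not change the rectifiable dimension. We may then assume that the normalized measures converge. Let $k\leq n$ be the rectifiable dimension of the limit.

\medskip\noindent\textbf{Step 1:} $\Gamma_i'$ has bounded index and short generators.

Since $G(p,1)$ is compact, there is $M_0$ such that among any $M_0+1$ of its elements, two satisfy $g^{-1}g'\in U$. As $\psi_i^{-1}(U)\subset\Gamma_i'$, it follows by passing to limits that $\Gamma_i(p_i,1)$ meets at most $M_0$ left cosets of $\Gamma_i'$ for large $i$. Once also $M_0\varepsilon_i\leq1$, Lemma \ref{lem:pigeon} shows that $[\Gamma_i:\Gamma_i']\leq M_0$, and that $\Gamma_i'$ is generated by
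\[ S_i:=\Gamma_i'(p_i,2M_0\varepsilon_i). \]

\medskip\noindent\textbf{Step 2:} $a\leq k$.

Each element of $U$ is a limit of elements of $\Gamma_i'$, and hence so is each element of $G_0$. Commutators of weight $a+1$ in $\Gamma_i'$ lie in the small sequence $H_i$, so they converge to $e$. Thus $G_0$ is nilpotent, and Lemma \ref{lem:dimension} gives $a\leq k$.

\medskip\noindent\textbf{Step 3:} A central series.

Let $\AAA_i\subset\aut(H_i)$ consist of the conjugations by elements of $\Gamma_i'(p_i,1)$. By Corollary \ref{cor:normalizer} with $\eta=1/2$, condition \eqref{eq:lip} holds on a substantial sequence of sets. After the re-scaling of Lemma \ref{lem:zoom}(2), Theorem \ref{thm:induction} applies with this value of $k$. It gives $M$, $s$, $a_1,\dots,a_s$, and subgroups $H_{i,j}$ and $L_{i,j}$.

For large $i$ we have $S_i^M\subset\Gamma_i'(p_i,1)$. In particular, all the subgroups $H_{i,j}$ and $L_{i,j}$ are normal in $\Gamma_i'$. Moreover, $S_i^M$ meets at most $M$ cosets of the kernel of the action of $\Gamma_i'$ on $L_{i,j}/H_{i,j+1}$. By Lemma \ref{lem:pigeon}, this kernel has index $\leq M$. The kernel of the action on $H_{i,j}/L_{i,j}$ has index $\leq M!$. So the intersection $\Gamma_i''$ of these $2s$ kernels has bounded index in $\Gamma_i$.

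Take the preimage in $\Gamma_i'$ of a central series of $\Gamma_i'/H_i$ with at most $a$ cyclic factors. Continue it with the chain in $H_i$, and intersect every term with $\Gamma_i''$. The result is a central series of $\Gamma_i''$ whose factors embed in the original ones.

A subgroup of an abelian group with $a_j$ generators also has $a_j$ generators. So, after refining, this series has at most
\[ a+\sum_ja_j\leq k+(n-k)=n \]
cyclic factors, and at most $n$ further factors of order $\leq M$. By Lemma \ref{lem:factors}, $\Gamma_i$ has an $n$-nilpotent subgroup whose index is bounded independently of $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $(\Omega,d',\mm')$ be given by Lemma \ref{lem:ball}. It is semi-locally simply connected \cite{W24}, and its universal cover $(\tilde\Omega,\tilde p)$ is an $\RCD(K',N+1)$ space \cite{MW19} of rectifiable dimension $n$. The group $\pi_1(\Omega,p)$ acts discretely on $\tilde\Omega$. Choose $\varepsilon\leq1/4$ such that Theorem \ref{thm:main} holds for $K'$ and $N+1$ with $2\varepsilon$.

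Subdividing a loop in $B_\varepsilon(p)$ and joining the division points to $p$ by geodesics, we can write its class as a product of classes of loops of length $\leq2\varepsilon$. Hence the image of $\pi_1(B_\varepsilon(p),p)$ in $\pi_1(\Omega,p)$ lies in the group generated by the elements with $|\gamma|_{\tilde p}\leq2\varepsilon$.

Having an $n$-nilpotent normal subgroup of index $\leq C$ is inherited by subgroups and by homomorphic images. Since $B_\varepsilon(p)\subset\Omega\subset B_1(p)$, the result follows from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jordan}]
For (1), let $\Gamma p$ have diameter $\leq D$. This orbit is covered by $C(K,N,D)$ balls of radius $\varepsilon/2$. So $\langle\Gamma(p,\varepsilon)\rangle$ has index $\leq C(K,N,D)$ in $\Gamma$, and Theorem \ref{thm:main} applies.

For (2), fix $p$ and let $\Gamma_j:=\langle\Gamma(p,j)\rangle$. Let $\mathcal S_j$ be the set of subgroups of $\Gamma_j$ that have index $\leq C(0,N)$ and are nilpotent of class $\leq n$. It is finite because $\Gamma_j$ is finitely generated. It is non-empty by Theorem \ref{thm:main}, applied to the $\RCD(0,N)$ space $(\varepsilon/j)X$.

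Intersection with $\Gamma_j$ maps $\mathcal S_{j+1}$ to $\mathcal S_j$. By K\"onig's Lemma there is a compatible sequence of such subgroups, and its union has the required index and class.
\end{proof}

\end{document}
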